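\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dehn twists and Torelli groups of blow-ups of $\CP^2$]{Dehn twists and the symplectic Torelli groups of blow-ups of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Li and Wu showed that the symplectic Torelli group of a rational surface with $c_1\cdot[\omega]>0$ is generated by squares of Dehn twists. We decide for every symplectic form on every blow-up of the projective plane whether this is so. Once the class of the form is reduced by Cremona moves, the answer is yes if and only if the two classes $(6;2^{\times 9},1)$ and $(4;2^{\times 2},1^{\times 9})$ have positive area.

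From ten blow-ups on, the answer can be no. There are then forms without Lagrangian spheres whose Torelli groups surject onto free abelian groups of arbitrarily large rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and result}

\subsection{Introduction}
Gromov proved in~\cite{Gr} that the symplectomorphism group of $\CP^2$ is connected. Blowing up can create new components, and one would like to know where they come from. The \emph{symplectic Torelli group} $\ct(\omega)$ of a closed symplectic four-manifold $(X,\omega)$ consists of the symplectic isotopy classes of symplectomorphisms that act trivially on homology. The square of the Dehn twist along a Lagrangian sphere is such a map. Let $\cd(\omega)\subset\ct(\omega)$ be the subgroup generated by all these squares. It is normal. A question going back to Donaldson asks whether
\begin{equation}\label{e:question}
\ct(\omega)=\cd(\omega).
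\end{equation}

The basic examples are the $n$-fold blow-ups $X_n$ of $\CP^2$. Seidel~\cite{Se} found nontrivial squared Dehn twists on monotone del Pezzo surfaces, and Evans~\cite{Ev} computed $\ct$ for the monotone $X_3$, $X_4$, $X_5$. The most general result we know of is due to J.~Li, T.-J.~Li and Wu~\cite{LLW}: equality~\eqref{e:question} holds on $X_n$ whenever $c_1\cdot[\omega]>0$. This covers all forms for $n\leqslant 9$, but not for any $n\geqslant 10$. On the other hand, Shevchishin--Smirnov~\cite{SS} and Smirnov~\cite{Sm} found symplectic mapping classes of a different origin on blow-ups of $T^2\times S^2$ and of $T^4$. Theirs come from symplectic tori of self-intersection~$-1$.

\subsection{Result}
We answer Donaldson's question for all symplectic forms on all $X_n$. Identify $H^2(X_n)$ with $H_2(X_n)$, and write $(d;m_1,\dots,m_n)$ for $dL-\sum m_iE_i$, where $L$ is the class of a line and the $E_i$ are the classes of the exceptional divisors. A vector $\alpha=(\mu;a_1,\dots,a_n)$ is \emph{reduced} if
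$$
a_1\geqslant\dots\geqslant a_n\geqslant 0\quad\text{and}\quad \mu\geqslant a_1+a_2+a_3,
$$
and \emph{strictly reduced} if all these inequalities are strict. Every symplectic form on $X_n$, $n\geqslant3$, is diffeomorphic to one with canonical class $K=-(3;1^{\times n})$ and with reduced cohomology class, see~\cite{LL1,KK}. Define
$$
B:=(3;1^{\times9}),\qquad T_k:=kB-E_{10}=(3k;k^{\times9},1),\qquad Q:=(4;2^{\times2},1^{\times9}).
$$
When pairing $\alpha$ with these vectors we set $a_i=0$ for $i>n$.

\begin{theorem}\label{t:main}
Let $\omega$ be a symplectic form on $X_n$, $n\geqslant3$, with canonical class $K$ and reduced class $\alpha=(\mu;a_1,\dots,a_n)$. Then $\ct(\omega)=\cd(\omega)$ if and only if $\alpha\cdot T_2>0$ and $\alpha\cdot Q>0$, that is,
\begin{equation}\label{e:region}
6\mu>2(a_1+\dots+a_9)+a_{10}\quad\text{and}\quad 4\mu>2(a_1+a_2)+a_3+\dots+a_{11}.
\end{equation}
More precisely:
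\begin{itemize}
\item[(i)] If \eqref{e:region} holds, then $\ct(\omega)=\cd(\omega)$, and this group is trivial if $\alpha$ is strictly reduced.
\item[(ii)] If $\alpha\cdot T_2\leqslant0$, set $r:=\lfloor a_{10}/(\alpha\cdot B)\rfloor\geqslant2$. Then $\ct(\omega)/\cd(\omega)$ surjects onto $\ZZ/3$ if $r=2$, and onto $\ZZ^{r-2}$ if $r\geqslant3$.
\item[(iii)] If $\alpha\cdot Q\leqslant0$, then $\ct(\omega)/\cd(\omega)$ surjects onto $\ZZ/2$.
\end{itemize}
\end{theorem}

\begin{corollary}
Equality~\eqref{e:question} holds for all symplectic forms on $X_n$, $n\geqslant 3$, if and only if $n\leqslant9$. For every $n\geqslant10$ and every $N$ there is a symplectic form on $X_n$ that has no Lagrangian sphere and whose Torelli group surjects onto $\ZZ^N$.
\end{corollary}

\begin{proof}
For $n\leqslant9$ the inequalities~\eqref{e:region} follow from $\mu^2>\sum a_i^2$ by Cauchy--Schwarz. For $r=N+2$ and small $\eps>0$ the vector $(3+\eps;1^{\times9},(3r+1)\eps)$ is reduced and has positive square. Append $n-10$ tiny entries, perturb to a strictly reduced vector, and apply~(ii). A strictly reduced class admits no Lagrangian sphere, by (R3) in \S\,\ref{ss:rec}.
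\end{proof}

\begin{remarks}
{\bf 1.} Blow up $\CP^2$, with lines of area $1$, by ten balls of equal capacity~$a$. This is possible for $a<1/\sqrt{10}=0.3162\ldots$, and \eqref{e:question} holds exactly for $a<6/19=0.3157\ldots$.

\smallskip
{\bf 2.} Blow up $S^2\times S^2$, with both factors of area $1$, by ten balls of capacity $a<1/\sqrt5$. The reduced class is $(2-a;(1-a)^{\times2},a^{\times9})$, and (iii) applies for $a\geqslant 4/9$.
\end{remarks}

\subsection{Interpretation}
The class $T_1$ is represented by a holomorphic torus when ten blown-up points lie on a cubic. For $k\geqslant2$, the class $T_k$ is represented when nine of them are the base points of a Halphen pencil of index $k$. Each of these is one complex condition on the points. If the class has non-positive area, a loop of configurations around the corresponding divisor has a symplectic monodromy. This is the mechanism behind the elliptic twists of~\cite{SS}. On a rational surface there are many relations among these twists. They kill the twists along all cubics, but they no longer suffice once $T_2$ or $Q$ takes part.

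\subsection{Method}
We follow the scheme by which Cristofaro-Gardiner, Frenkel and Schlenk~\cite{CFS} solved the problem of embedding ellipsoids into integral polydiscs: a few explicit homology classes give obstructions, and Cremona reduction shows that there are no others. The reduction method goes back to~\cite{LL1,BP,KK}. For the existence of an embedding the relevant curves are the exceptional spheres, which have index~$0$. For the Torelli group they are the curves of index~$-2$.

Our obstructions (Method~1) are built from Kronheimer's counts for families of symplectic forms~\cite{Kr}. The idea of combining such counts into an invariant of mapping classes is Smirnov's, see~\cite{Sm}. Here $b_+=1$ and $b_1=0$, and the combinations are dictated by the wall crossing formula. The converse (Method~2) compares spaces of almost complex structures by inflation, as in~\cite{M2,LLW,AKP}. Reduction then leaves only $(-2)$-spheres and cubics to be studied.

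\subsection{Outlook}
In cases (ii) and (iii) we only find abelian quotients of $\ct/\cd$. It would be interesting to know these groups.

\section{Methods of proof}

Write $X=X_n$. All symplectic forms and almost complex structures on $X$ have canonical class $K$, and every almost complex structure is assumed to be tamed by some symplectic form. A \emph{$J$-curve} is an irreducible simple $J$-holomorphic curve, and a \emph{$J$-cycle} is a sum of $J$-curves with positive integral coefficients. Set
$$
k(A):=\tfrac12(A^2-K\cdot A).
$$

\subsection{Recollections}\label{ss:rec}
The \emph{simple roots} are $R_0=L-E_1-E_2-E_3$ and $R_i=E_i-E_{i+1}$. The reflection $C\mapsto C+(C\cdot R_0)R_0$ is the Cremona transform. Together with the permutations of the $E_i$ it generates a Coxeter group $W$, whose elements are induced by diffeomorphisms and fix $K$. A \emph{root} is a $W$-image of a simple root. Up to sign, each root is \emph{positive}, i.e., a sum of simple roots. We use the following facts.

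\begin{itemize}
\item[(R1)] The classes of symplectic forms form an open convex cone $\cc$, which contains all reduced vectors with positive entries and positive square. The set of exceptional classes does not depend on the form, and for every $J$ each of them is represented by a connected cycle of rational $J$-curves~\cite{LL1}.
\item[(R2)] Cohomologous forms are related by a diffeomorphism that acts trivially on homology~\cite{M1,LL1,KK}. We can thus write $\ct(\alpha)$ and $\cd(\alpha)$.
\item[(R3)] The class of a Lagrangian sphere or of a symplectic $(-2)$-sphere is a root~\cite{LW}.
\item[(R4)] If $A\in\cc$ is integral and $k(A)\geqslant0$, then for every $J$ there is a $J$-cycle of class $A$ through any $k(A)$ points. This follows from Taubes' theory and Gromov compactness, see~\cite[\S\,2.1]{MO}.
\item[(R5)] If $\omega$ tames $J$ and $C$ is an embedded $J$-curve with $C^2\geqslant0$, then for all $t\geqslant0$ some form of class $[\omega]+tC$ tames $J$; see~\cite{M2}, and~\cite{CPP} for a complete proof.
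\end{itemize}
We also use the light cone inequality: non-zero classes $A,A'$ with non-negative square and positive degree satisfy $A\cdot A'\geqslant\sqrt{A^2A'^2}$, and $A\cdot A'>0$ if $A^2>0$.

\subsection{Translation to a problem on curves of index $-2$}
A \emph{wall curve} is an embedded symplectic sphere of square $-2$ or torus of square $-1$, and its class is a \emph{wall class}. Both are called \emph{$\alpha$-obstructive} if they pair non-positively with $\alpha\in\cc$. Since the intersection form is negative definite on $\alpha^\perp$, the hyperplanes orthogonal to wall classes are locally finite in $\cc$. In particular, for $\alpha,\alpha'\in\cc$ the set
$$
\mathcal W(\alpha,\alpha'):=\{\text{wall classes }C\mid \alpha\cdot C\leqslant0<\alpha'\cdot C\}
$$
is finite.

A \emph{family} is a smooth $X$-bundle, whose structure group acts trivially on homology, together with a fibrewise almost complex structure $J_z$. A fibre is \emph{$\alpha$-tame} if it is tamed by a form of class $\alpha$. This is an open condition. If all fibres are $\alpha$-tame, a partition of unity yields fibrewise taming forms of class $\alpha$, and the set of choices is convex. Moser's argument then defines a \emph{monodromy} homomorphism from the fundamental group of the base to $\ct(\alpha)$, up to conjugation.

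\begin{proposition}\label{p:tame}
A generic family over a compact base $\Sigma$ of dimension at most two has the following properties.
\begin{itemize}
\item[(i)] Each fibre contains at most one holomorphic wall curve, and none if $\dim\Sigma\leqslant1$. Every other $J_z$-curve pairs positively with all of $\cc$.
\item[(ii)] For $\alpha\in\cc$, a fibre is $\alpha$-tame if and only if it contains no $\alpha$-obstructive holomorphic wall curve.
\end{itemize}
\end{proposition}

\begin{proof}
We can assume that the bundle is trivial. Fix a countably infinite set $P\subset X$. For a $J$-curve $C$ let $g(C)$ be its arithmetic genus and $g(C)-\delta(C)$ its geometric genus. Then $0\leqslant\delta(C)\leqslant g(C)$, with $\delta(C)=0$ only if $C$ is embedded, and the index of $C$ is $2k(C)-2\delta(C)$. By transversality for simple curves, in a generic family any distinct curves $C_1,\dots,C_s$ in one fibre satisfy
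\begin{equation}\label{e:generic}
\sum_i\bigl(k(C_i)-\delta(C_i)\bigr)-\#\Bigl(P\cap\bigcup_iC_i\Bigr)\,\geqslant\,-\tfrac12\dim\Sigma\,\geqslant\,-1.
\end{equation}

(i) Since $k(C)=C^2+1-g(C)$, we get $C^2\geqslant g(C)+\delta(C)-2$. A curve of negative square is therefore an exceptional sphere or a wall curve. Wall curves have $k=-1$. Now use \eqref{e:generic}, (R1) and the light cone inequality.

(ii) The condition is clearly necessary. Assume that it holds for $J=J_z$. By~(i), the classes in $\cc$ that are positive on all $J$-curves form an open convex cone $\cp$, and $\alpha\in\cp$. Scaling down and perturbing a taming form $\omega$, we can write $\alpha=[\omega]+tA'$ with $t>0$ and $A'\in\cp$ integral. Let $A=NA'$, with $N\geqslant3$ so large that $k(A)\geqslant2$ and $A-K-3A'\in\cp$. By (R5) it suffices to find an embedded $J$-curve of class $A$.

Take a cycle $\sum n_iC_i$ of class $A$ through $k(A)$ points of $P$. Write it as $M+Z$, where $M$ is the sum of the $C_i$ with $C_i^2\geqslant0$, each taken once. Curves of negative square have $k\leqslant0$, and $k(C+C')=k(C)+k(C')+C\cdot C'$. Hence \eqref{e:generic} gives
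\begin{equation}\label{e:count}
k(A)-k(M)+\sum_{i<j}C_i\cdot C_j+\sum_i\delta(C_i)\,\leqslant\,1,
\end{equation}
with the sums taken over the components of $M$. If $Z\neq0$, then
$$
2k(A)-2k(M)=(A-K)\cdot Z+M\cdot Z\geqslant3,
$$
contradicting \eqref{e:count}. So $Z=0$. If $M$ splits into two cycles $M_1,M_2$, then $M_1\cdot M_2\leqslant1$ by~\eqref{e:count}, while $M_i^2=A\cdot M_i-M_1\cdot M_2\geqslant N-1\geqslant2$. This violates the light cone inequality. Hence $M$ is a single curve.

Repeating this with $k(A)$ other points of $P$ we obtain a second curve $M'$. By \eqref{e:generic} we have $M\neq M'$ and $\delta(M)+\delta(M')\leqslant1$. One of the two curves is thus embedded.
\end{proof}

Call $J$ \emph{$\alpha$-admissible} if no almost complex structure near $J$ has an $\alpha$-obstructive holomorphic wall curve. By Gromov compactness, this holds if $J$ is $\alpha'$-tame and no class in $\mathcal W(\alpha,\alpha')$ is represented by a $J$-cycle. By Proposition~\ref{p:tame}, a small generic perturbation makes an $\alpha$-admissible family $\alpha$-tame over any given loop or homotopy of loops. Hence \emph{$\alpha$-admissible families also have a monodromy in $\ct(\alpha)$}. This allows us to use families of complex surfaces without knowing whether $\alpha$ is a K\"ahler class.

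\subsection{Two methods}\label{ss:methods}
Let $T$ be a class with $k(T)=-1$. Consider a family $Y$ over a compact oriented surface $\Sigma$, with fibrewise taming forms $\omega_z$ such that $[\omega_z]\cdot T\leqslant0$ for $z\in\partial\Sigma$. Twist the canonical spin$^c$ structure of the fibres by a class $x\in H^2(Y;\ZZ)$ that restricts to~$T$. The Seiberg--Witten equations, perturbed as in~\cite{Ta} by a large multiple of $\omega_z$, have no solutions over the points with $[\omega_z]\cdot T\leqslant0$. Following~\cite{Kr}, let $q_T(Y)\in\ZZ$ be the signed number of solutions over $\Sigma$. It does not depend on $x$. It is additive under gluing, is invariant under deformations of the forms that respect the boundary condition, and vanishes if $[\omega_z]\cdot T\leqslant0$ for all $z$.

In a holomorphic family in which $K-T$ is never effective, the groups $H^0$ and $H^1$ of $\mathcal O(T)$ are locally the kernel and cokernel of a holomorphic matrix. This matrix is square since $k(T)=-1$. Let $\Phi_T$ be its determinant. It vanishes where $T$ is effective. Over a disc, a zero is simple if and only if $h^0=1$ there and the section does not extend to first order.

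\medskip\noindent
{\bf Method 1 (Obstructive classes)}
{\it With a suitable sign convention for $q_T$ the following holds.
\begin{itemize}
\item[(a)] If $\Sigma$ is closed and $[\omega_z]\cdot(K-T)<0$ for all $z$, then $q_T(Y)=-I(x)$, where $I(x)=\int_Ye^x\,\mathrm{Td}(T^{\rm vert}Y)$ is the degree of the index bundle of the Dirac operators.
\item[(b)] If $Y$ is a holomorphic family over a disc, the $\omega_z$ are K\"ahler, and $K-T$ is never effective, then $q_T(Y)$ is the number of zeros of $\Phi_T$, counted with multiplicity.
\end{itemize}}

\smallskip
Both are cases of the wall crossing formula for families~\cite{LL2,BK}. Since $b_+=1$, there is a second chamber, reached by perturbing with a large negative multiple of $\omega_z$. For closed $\Sigma$ the formula says that the counts in the two chambers differ by the degree of the index bundle. In (a) the second count vanishes, by Taubes' estimate applied to $K-T$. The formula is proved by identifying the extra ends of the moduli space joining the two chambers with the reducible solutions at which the Dirac operator has a kernel. It therefore holds relative to $\partial\Sigma$, provided that over $\partial\Sigma$ no irreducible solution occurs on the way and the Dirac operator at the reducible solution is invertible. This is the case in~(b): irreducible solutions correspond to effective divisors of class $T$ or $K-T$, and the Dirac operator is $\bar\partial+\bar\partial^*$. The second count again vanishes, and the relative degree is the winding number of $\Phi_T$.

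\medskip
For the second method, let $C$ be a $J$-holomorphic $\alpha$-obstructive wall curve. We call $(J,C)$ a \emph{wall point} if all $\alpha$-obstructive holomorphic wall curves for structures near $J$ have class $[C]$. Since $C^2<0$, the curve $C$ is the only $J$-cycle in its class, so these curves are close to $C$. The normal Cauchy--Riemann operator of $C$ has index $-2$, and it is injective since $C^2<0$, see~\cite{HLS}. The structures near $J$ for which $C$ persists thus form a submanifold of codimension two, the \emph{wall}, whose complement is $\alpha$-admissible. The monodromy around a small disc transverse to the wall is the \emph{meridian} of $(J,C)$. It is an element of $\ct(\alpha)$, defined up to conjugation and inversion, and it is constant along paths of wall points.

\begin{lemma}\label{le:deform}
Assume that $\alpha\cdot C=0$.
\begin{itemize}
\item[(i)] If $\alpha$ is positive on all $J$-curves other than $C$, then $(J,C)$ is a wall point.
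\item[(ii)] Let $\omega_s$, $s\in[0,1]$, be symplectic forms for which $C$ is symplectic. If $(J_0,C)$ and $(J_1,C)$ are wall points tamed by $\omega_0$ and $\omega_1$, then their meridians agree.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Obstructive wall curves for a sequence $J_\nu\to J$ lie in finitely many classes. A limit of such curves is a $J$-cycle with non-positive $\alpha$-area, hence a multiple $jC$. Since its square is at least $-2$, we have $j=1$.

(ii) Join $J_0$ to $J_1$ by $\omega_s$-tame structures for which $C$ is holomorphic, and perturb this path slightly on $X\setminus C$ to a generic one. Then all other curves have non-negative index, hence positive $\alpha$-area. By (i) this is a path of wall points.
\end{proof}

\noindent
{\bf Method 2 (Reduction to meridians)}
{\it Let $\alpha,\alpha'\in\cc$. Assume that $\ct(\alpha')$ is trivial and that $\alpha\cdot C=0$ for all $C\in\mathcal W(\alpha,\alpha')$. Then $\ct(\alpha)$ is normally generated by meridians of wall points with class in $\mathcal W(\alpha,\alpha')$.}

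\begin{proof}
Given $f\in\ct(\alpha)$, endow its mapping torus with a generic tame $J$. By Proposition~\ref{p:tame} this family is also $\alpha'$-tame. Since $\ct(\alpha')$ is trivial, it extends to an $\alpha'$-tame family over a disc, which we perturb to a generic one. A fibre that is not $\alpha$-tame contains a wall curve with class in $\mathcal W(\alpha,\alpha')$. It is a wall point by Lemma~\ref{le:deform}~(i), and by genericity the disc is transverse to the wall there. There are thus finitely many such fibres, and $f$ is a product of conjugates of their meridians and their inverses.
\end{proof}

\section{First applications of the reduction method}

\subsection{The classes of $(-1)$-tori}
A \emph{torus class} is a wall class of square $-1$.

\begin{lemma}\label{le:reduce}
Every torus class $T$ has non-negative entries. By ordering and by Cremona transforms that lower the degree it is taken to some $T_k$, $k\geqslant1$. If $\alpha$ is reduced, none of these steps increases $\alpha\cdot T$.
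\end{lemma}

\begin{proof}
Make a torus of class $T$ holomorphic. It is not a component of a cycle of rational curves, so $T\cdot E\geqslant0$ for every exceptional class $E$ by (R1). Taking $E=E_i$ and $E=L-E_1-E_2$ we see that all entries of $T$ are non-negative. The same holds for all $W$-images of $T$.

Ordering $T$ does not increase $\alpha\cdot T$. If $T$ is ordered but not reduced, then $T\cdot R_0<0$. The Cremona transform then lowers the degree and changes $\alpha\cdot T$ by $(T\cdot R_0)(\alpha\cdot R_0)\leqslant0$. We thus arrive at a reduced vector $(d;m_1,\dots,m_n)$ with
$$
\sum m_i=3d+1,\qquad\sum m_i^2=d^2+1.
$$
Set $k=m_3$, $x=m_1-k$, $y=m_2-k$ and $z=d-3k\geqslant x+y$. Computing $\sum m_i(m_i-k)$ from the two equations we find
$$
k-1=(dz-m_1x-m_2y)+\sum_{i\geqslant4}m_i(k-m_i).
$$
The first bracket is at least $(d-m_1)z\geqslant2kz$. Hence $k\geqslant1$ and $z=x=y=0$. For $k=1$ we get $T_1$. For $k\geqslant2$, each $m_i$ strictly between $0$ and $k$ contributes at least $k-1$ to the sum. So there is exactly one such entry, and it equals $1$ because $\sum m_i=9k+1$.
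\end{proof}

In particular, there are no torus classes for $n\leqslant9$. Since $\alpha\cdot B>0$, every torus class $T$ satisfies
\begin{equation}\label{e:first}
\alpha\cdot T\geqslant\alpha\cdot T_1\quad\text{for reduced }\alpha\in\cc.
\end{equation}
For a set $I$ of ten indices define the \emph{cubic class} $C_I:=3L-\sum_{i\in I}E_i$.

\begin{proposition}\label{p:cubic}
Let $\alpha\in\cc$ be reduced and satisfy~\eqref{e:region}. Then every $\alpha$-obstructive torus class is a cubic class $C_I$. Moreover, either all these sets $I$ contain $\{1,\dots,9\}$, or all are contained in $\{1,\dots,11\}$.
\end{proposition}

\begin{proof}
Any two obstructive torus classes satisfy
\begin{equation}\label{e:orth}
T\cdot T'\leqslant0,
\end{equation}
since otherwise $(T+T')^2\geqslant0$ and so $\alpha\cdot(T+T')>0$.

Let $T$ be obstructive. Then all vectors in its reduction are obstructive. As $\alpha\cdot T_k\geqslant\alpha\cdot T_2>0$ for $k\geqslant2$, the last one is $T_1$. If $T$ is not a cubic class, consider the last ordered vector of degree $>3$ in the reduction. It is a Cremona transform of a cubic class, and hence one of
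$$
(4;2^{\times2},1^{\times9}),\qquad(5;3,2^{\times2},1^{\times9}),\qquad(6;3^{\times3},1^{\times10}).
$$
The first is $Q$, which is not obstructive. The other two have product $1$ and $2$ with $T_1$, contradicting~\eqref{e:orth}.

For cubic classes, \eqref{e:orth} reads $\#(I\cap I')\geqslant9$. Assume that an obstructive $I$ contains an index $\geqslant12$. Since $\alpha$ is ordered, the sets $\{1,\dots,9,j\}$ with $j=10,11,12$ are then obstructive. A set of ten indices that shares nine with each of these three sets contains $\{1,\dots,9\}$.
\end{proof}

\subsection{Classes without obstructive wall curves}
For $c_1\cdot\alpha>0$ the next lemma is contained in~\cite{LLW}.

\begin{lemma}\label{le:start}
Let $\alpha\in\cc$ be strictly reduced with $\alpha\cdot T_1>0$.
\begin{itemize}
\item[(i)] A generic family over a base of dimension at most two whose fibres are tamed by forms with reduced classes is $\alpha$-tame.
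\item[(ii)] The group $\ct(\alpha)$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{e:first} no torus is $\alpha$-obstructive. A holomorphic $(-2)$-sphere pairs positively with a reduced class. It is thus a positive root and not $\alpha$-obstructive. Now apply Proposition~\ref{p:tame}.

(ii) Take a generic tame $J$ on the mapping torus of $f\in\ct(\alpha)$. Every rational $J_z$-curve has $c_1\geqslant1$. The classes $E_i$ are therefore represented in each fibre by unique, disjoint, embedded spheres, which depend smoothly on $z$. Blow them down. The resulting $\CP^2$-bundle over the circle is trivial by~\cite{Gr}, and it contains a loop of ball packings. Shrink the balls by a common factor. The loop of their centres contracts, since the ordered configuration space of $\CP^2$ is simply connected. Blowing up again, we extend the mapping torus to a family over the disc with fibre classes $(\mu;ta_1,\dots,ta_n)$, $0<t\leqslant1$. By (i) a perturbation of it is $\alpha$-tame, and so $f=1$.
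\end{proof}

\subsection{Ample classes}
Let $M_n$ be the manifold of sequences $(p_1,\dots,p_n)$ in which $p_1\in\CP^2$ and $p_{i+1}$ lies in the blow-up at $p_1,\dots,p_i$. It carries a holomorphic family with fibre $X_n$. This family has fibrewise K\"ahler forms in a strictly reduced class $\kappa_0$, obtained by taking blow-ups of rapidly decreasing size.

\begin{lemma}\label{le:ample}
Let $C$ be a root or a $W$-image of some $T_k$, $k\geqslant1$. Then there is a class $\kappa_C$ with $\kappa_C\cdot C<0$ that is ample over a non-empty Zariski open subset of $M_n$.
\end{lemma}

\begin{proof}
Ampleness is Zariski open, and $W$ acts birationally on configurations of points by changing the marking~\cite{DO}. We can thus assume that $C=-R_i$, where $\kappa_0$ will do, or that $C=T_k$ and $n=10$.

Blow up nine very general points, and denote by $B$ also the cubic through them. The Picard group of this surface injects into that of $B$, and so $B\cdot\Gamma\geqslant1$ for every curve $\Gamma\neq B$. Take an ample integral class $H_0$ and set $H=H_0+NB$, so that $H^2\geqslant2N$. A curve $\Gamma$ with multiplicity $m\geqslant1$ at a very general point has $\Gamma^2\geqslant m(m-1)$, by~\cite{EL}. Hence $H\cdot\Gamma\geqslant m\sqrt N$: for $m=1$ because $B\cdot\Gamma\geqslant1$, and for $m\geqslant2$ by the light cone inequality. By Nakai's criterion, $H-sE_{10}$ is ample for $0<s<\sqrt N$. Take $s=kH_0\cdot B+1$ and $N$ large.
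\end{proof}

\section{Applications of Method 1}

In this section we prove parts (ii) and (iii) of Theorem~\ref{t:main}. Thus $n\geqslant10$. Blowing down the classes
$$
F_1=L-E_1-E_2,\qquad F_j=E_{j+1}\quad(2\leqslant j\leqslant n-1)
$$
takes $X_n$ to $S^2\times S^2$, whose anticanonical class is $(4;2,2)$. For $n\geqslant11$ set
$$
Q_i:=(4;2,2)-(F_1+\dots+F_{10})+F_i,\qquad i=1,\dots,10.
$$
Then $Q_1=Q$, the other $Q_i$ are cubic classes, and $Q_{10}=T_1$. For reduced $\alpha$ we have $\alpha\cdot Q_i\leqslant\alpha\cdot Q$. In case~(ii) we count the classes $T_0=-E_{10},T_1,\dots,T_r$, and in case~(iii) the classes $Q_1,\dots,Q_{10}$. All counted classes have $k=-1$ and pair non-positively with $\alpha$. Define
$$
\theta_k:=q_{T_k}-2q_{T_{k-1}}+q_{T_{k-2}}\quad(2\leqslant k\leqslant r),\qquad
\theta:=q_{Q_1}+\dots+q_{Q_{10}}.
$$

\subsection{Families over the sphere}

\begin{lemma}\label{le:closed}
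Let $Y$ be a family over $S^2$ with taming forms whose classes are reduced. Then $\theta_k(Y)=(2k-1)u$ for an integer $u$ that does not depend on $k$, and $\theta(Y)$ is even.
\end{lemma}

\begin{proof}
Let $\alpha_0=(3-\eps_1;2-\eps_1,1-\eps_1,\eps_2,\dots,\eps_{n-1})$ with $\eps_1>\dots>\eps_{n-1}>0$ small, so that $\alpha_0\cdot F_j=\eps_j$. By Lemma~\ref{le:start}~(i) we can deform the forms to forms of class $\alpha_0$. Since $\alpha_0\cdot(K-T)<0$ for all counted classes $T$, part (a) of Method~1 applies.

On $X_m$ with $m\geqslant2$, an exceptional class of minimal area is represented by an embedded sphere for every tame $J$, see~\cite{Pi}. For a reduced class and $m\geqslant3$ the class $E_m$ has minimal area~\cite{KK}, and on the remaining $X_2$ the class $F_1$ does. We can therefore blow down $F_{n-1},\dots,F_1$ fibrewise. We obtain bundles $Y=Y_{n-1},\dots,Y_0$, where $Y_0$ has fibre $S^2\times S^2$, and $Y_j$ is the blow-up of $Y_{j-1}$ along a section $\sigma_j$, with exceptional class $f_j$. The Chern classes of a blow-up are given by the same formulae as in the holomorphic case. Hence for $x\in H^2(Y_{j-1})$ the number $I(x)$ does not change under pull-back, and
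\begin{equation}\label{e:blowup}
I(x-f_j)=I(x)-x\cdot\sigma_j.
\end{equation}

The fibre of $Y_8$ is $X_9$. Let $b$ be the first Chern class of its vertical tangent bundle. Then $kb-f_9$ restricts to $T_k$, and by~\eqref{e:blowup}
$$
I(kb-f_9)=\Bigl(\frac{k^3}6+\frac{k^2}4\Bigr)b^3+(\text{an affine function of }k).
$$
Taking second differences we find $\theta_k(Y)=(2k-1)u$ with $u=-b^3/2$. Since $2u$ and $3u=\theta_2(Y)$ are integers, so is $u$.

Let $c$ be the first Chern class of the vertical tangent bundle of $Y_0$. Applying~\eqref{e:blowup} to the ten classes $c-\sum_{j\leqslant10,\,j\neq i}f_j$ and adding up, we get
$$
-\theta(Y)=10\,I(c)-9\sum_{j\leqslant10}c\cdot\sigma_j+8\sum_{j<l\leqslant10}f_j\cdot\sigma_l.
$$
The images of the $\sigma_j$ in $Y_0$ differ by classes in the fibre $S^2\times S^2$, on which $c$ is even. The ten numbers $c\cdot\sigma_j$ thus have the same parity, and $\theta(Y)$ is even.
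\end{proof}

\subsection{Two homomorphisms}
A \emph{filling} of $f\in\ct(\alpha)$ is a family over the disc, with taming forms whose classes are reduced, that restricts on the boundary to the symplectic mapping torus of $f$. Fillings exist by Lemma~\ref{le:start}: a generic $J$ on the mapping torus is $\alpha_0$-tame, we can interpolate linearly between the taming forms, and $\ct(\alpha_0)$ is trivial. Two fillings glue to a family over $S^2$. By Lemma~\ref{le:closed}, evaluating on a filling thus defines maps
\begin{align*}
(\theta_2,\dots,\theta_r)&\colon\ct(\alpha)\to\ZZ^{r-1}/\,\ZZ\,(3,5,\dots,2r-1)&&\text{in case (ii)},\\
\theta&\colon\ct(\alpha)\to\ZZ/2&&\text{in case (iii)}.
\end{align*}
They are homomorphisms, because all counts vanish on a family of class $\alpha$ over a pair of pants. The first target is $\ZZ/3$ if $r=2$ and $\ZZ^{r-2}$ if $r\geqslant3$.

For small $\eps>0$ consider the class
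\begin{equation}\label{e:perturb}
\alpha':=\alpha-\eps K+\eps^2\kappa_0\,\in\,\cc.
\end{equation}
It is strictly reduced, since $K$ is orthogonal to the roots. Any given class $T$ with $K\cdot T=1$ and $\alpha\cdot T\leqslant0$ has $\alpha'\cdot T<0$.

\begin{lemma}\label{le:vanish}
Both homomorphisms vanish on $\cd(\alpha)$.
\end{lemma}

\begin{proof}
Let $\tau$ be the Dehn twist along a Lagrangian sphere $S$. By (R3) we have $(\alpha'-\alpha)\cdot S\neq0$. Choose a closed form $\gamma$ of class $\alpha'-\alpha$ that on a Weinstein neighbourhood of $S$ is the pull-back of a round area form. By Seidel~\cite[\S\,1]{Se}, for small $s\geqslant0$ the map $\tau^2$ extends to a smooth family of symplectomorphisms for the forms $\omega+s\gamma$, supported in this neighbourhood, which for $s>0$ are symplectically isotopic to the identity. This gives a filling of $\tau^2$ with classes on the segment $[\alpha,\alpha']$. All counted classes have non-positive area on all its fibres, so all counts vanish.
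\end{proof}

\subsection{Holomorphic discs}

\begin{lemma}\label{le:disc}
Consider a germ of a holomorphic curve in $M_n$ along which each counted class $T$ has $\Phi_T$ vanishing to some order $o_T\in\{0,1,\dots,\infty\}$. Then there is a filling $Y$ of an element of $\ct(\alpha)$ with $q_T(Y)=o_T$ for all $T$ with $o_T\leqslant1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:ample} to the counted classes and to the classes in $\mathcal W(\alpha,\kappa_0)$; for $T_0$ use $\kappa_0$. Perturb the germ, keeping its $1$-jet, so that it meets the resulting Zariski open sets. On a small disc, all the classes $\kappa_C$ are then ample away from the centre, and the orders $o_T\leqslant1$ have not changed. In particular, the boundary is $\alpha$-admissible.

After a small generic perturbation the boundary family is tamed by forms of class $\alpha$, and it is still tamed by the K\"ahler forms of classes $\kappa_0$ and $\kappa_T$. Linear interpolation from $\kappa_0$ to $\alpha$ in a collar yields a filling $Y$. To compute $q_T(Y)$, deform the boundary forms linearly to the K\"ahler forms of class $\kappa_T$. The area of $T$ stays non-positive, and part (b) of Method~1 applies since $K-T$ has negative degree.
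\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}~(ii)]
Fix $k\in\{2,\dots,r\}$. Choose distinct points $p_1,\dots,p_9$ on a smooth cubic such that the normal bundle $\mathcal N$ of its proper transform $B$ has order exactly $k$. Then $|jB|=\{jB\}$ for $j<k$, while $|kB|$ is a pencil without base points. Take the other points general. Then $T_j$ is not effective for $j<k$, and $\mathcal O(T_k)$ has a unique section up to scale, which vanishes nowhere on $B$.

Move $p_9$ along the cubic with non-zero speed. Then $\mathcal N^k$ moves with non-zero speed in $\operatorname{Pic}^0(B)$, and so the section does not extend to first order. Hence $o_{T_k}=1$ and $o_{T_j}=0$ for $j<k$. Lemma~\ref{le:disc} gives a filling with $\theta_k=1$ and $\theta_j=0$ for $j<k$. These $r-1$ vectors generate $\ZZ^{r-1}$. Together with Lemma~\ref{le:vanish} this proves~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}~(iii)]
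Take ten general points on a smooth cubic, with proper transform $C$ of class $Q_{10}$, and take the other points general. For $i\leqslant9$ we have $Q_i=C+F_i-E_{11}$. The restriction of $\mathcal O(C+F_i)$ to $C$ has degree zero and is non-trivial. So $|C+F_i|$ has only one member, and $Q_i$ is not effective. Now move $p_{10}$ transversally off the cubic. Then $o_{Q_{10}}=1$, and Lemma~\ref{le:disc} gives a filling with $\theta=1$. Together with Lemma~\ref{le:vanish} this proves~(iii).
\end{proof}

\section{The region $\alpha\cdot T_2>0$, $\alpha\cdot Q>0$}

We identify the meridians that occur in Method~2, and then prove Theorem~\ref{t:main}~(i).

\subsection{Spheres}
The local model in the following proof is the one studied in~\cite{Kr,Se}.

\begin{lemma}\label{le:sphere}
The meridian of a wall point $(J,S)$, where $S$ is a sphere with $\alpha\cdot S=0$, lies in $\cd(\alpha)$.
\end{lemma}

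\begin{proof}
We can assume that $J$ is a fibre of a generic family over a disc. By Proposition~\ref{p:tame} it is tamed by a form $\omega'$ of class $\alpha-\eps S$, with $\eps>0$ small. A punctured neighbourhood of $S$ is symplectomorphic to a spherical shell in $\CC^2/\pm1$. Filling in the shell we obtain a symplectic orbifold $(\bar X,\bar\omega)$, whose class pulls back to $\alpha$. Identify a neighbourhood of its singular point symplectically with a neighbourhood of $0$ in the cone $\{w_1^2+w_2^2+w_3^2=0\}\subset\CC^3$, and extend the complex structure of the cone to a compatible almost complex structure on $\bar X$.

Let $J_0$ be the induced structure on the resolution $X$. It is tamed by the blow-ups of $\bar\omega$ of small size, and these are joined to $\omega'$ by varying the size. Every $J_0$-curve other than $S$ has positive $\bar\omega$-area. By Lemma~\ref{le:deform}, $(J_0,S)$ is a wall point with the same meridian as $(J,S)$.

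For small $t\in\CC$ replace the cone by $\{w_1^2+w_2^2+w_3^2=t^2\}$, identifying the boundary collars by symplectic parallel transport and interpolating the almost complex structures there. The simultaneous resolution yields a family $J_t$ through $J_0$. It is transverse to the wall, since $S$ has normal bundle $\mathcal O(-1)\oplus\mathcal O(-1)$ in the total space. For $t\neq0$ the standard form of $\CC^3$ and $\bar\omega$ glue to a taming form of class $\alpha$. When $t$ runs once around $0$, the value $t^2$ does so twice. By the symplectic Picard--Lefschetz theorem, the monodromy is the square of the Dehn twist along the vanishing cycle.
\end{proof}

\subsection{Cubics}

\begin{proposition}\label{p:trivial}
Let $\alpha\in\cc$ be strictly reduced and satisfy~\eqref{e:region}. Then the meridian of every wall point $(J,C)$, where $C$ is a torus with $\alpha\cdot C=0$, is trivial.
\end{proposition}

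\begin{proof}
By Proposition~\ref{p:cubic}, $C$ has a cubic class $C_I$. We first check that the meridian depends only on $I$. Choose a generic structure for which $C$ is holomorphic. Its rational curves have $c_1\geqslant1$. The $E_i$ are therefore represented by disjoint embedded spheres, which meet $C$ once if $i\in I$ and not at all otherwise. Blowing them down takes $C$ to a symplectic torus of degree three in $\CP^2$, and by Sikorav~\cite{Si} such a torus is symplectically isotopic to a complex cubic. After shrinking the balls we can move their centres freely, on the cubic for $i\in I$ and off the cubic otherwise. Hence, up to a homologically trivial diffeomorphism, any two pairs consisting of a symplectic form and a symplectic torus of class $C_I$ are deformation equivalent; compare~\cite{OO}. By Lemma~\ref{le:deform}~(ii) it thus suffices to find one wall point of class $C_I$ with trivial meridian.

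We look for it in $M_n$. Since $\alpha$ and $\kappa_0$ are both strictly reduced, $\mathcal W(\alpha,\kappa_0)$ contains no roots. A point of $M_n$ is therefore $\alpha$-admissible if no obstructive cubic class is effective. It is a wall point if exactly one such class $T$ is effective and $T$ is represented by a smooth elliptic curve. A holomorphic disc through such a point is transverse to the wall if $\Phi_T$ has a simple zero, since then the curve does not deform to first order. We distinguish the two cases of Proposition~\ref{p:cubic}.

\medskip\noindent
{\bf Case 1. All obstructive sets contain $\{1,\dots,9\}$.}
Let $I=\{1,\dots,9,j\}$. Fix general points $p_i$ for $i\neq j$, and let $p_j$ run through the exceptional curve $E_1$. On this sphere an obstructive class is effective only at the point where $E_1$ meets the cubic through $p_1,\dots,p_9$. This is a transverse wall point of class $C_I$. Its meridian bounds the complementary disc, which is $\alpha$-admissible, and so the meridian is trivial.

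\medskip\noindent
{\bf Case 2. All obstructive sets are contained in $\{1,\dots,11\}$, and $n\geqslant11$.}
For $i\leqslant11$ let $D_i\subset M_{11}$ be the set where the cubic class of $\{1,\dots,11\}\setminus\{i\}$ is effective, and let $U$ be the complement of $D_1\cup\dots\cup D_{11}$. The bundle $M_n\to M_{11}$ has simply connected fibres, and the family over the preimage of $U$ is $\alpha$-admissible. We thus have a monodromy $\rho\colon\pi_1(U)\to\ct(\alpha)$. We show that $\rho$ kills a meridian of each $D_i$.

Given $x_1,\dots,x_{11}\in\CC$ and a polynomial $g$ of degree at most $10$, let $p_i$ be the point over $x_i$ on the proper transform of the graph $y=g(x)$. This defines a chart of $M_{11}$, in which the $x_i$ may coincide. In this chart $D_i=\{\Phi_i=0\}$, where $\Phi_i$ is the determinant of the map
$$
\{\text{polynomials of degree}\leqslant3\}\longrightarrow\CC[x]\Big/\prod_{j\neq i}(x-x_j),\qquad F\mapsto F(x,g(x)),
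$$
between spaces of dimension ten.

Let $\Gamma=\{F_0=0\}$ be a general cubic close to $y=x^3$, and let $g_\Gamma$ be the Taylor polynomial of degree ten, at $x=0$, of its branch near the origin. By generality $\Gamma$ is smooth, and no other cubic meets this branch with multiplicity nine at $x=0$. Take as base point $x_1=\dots=x_{11}=0$ and $g=g_\Gamma+x^{10}$. At this point the kernel of the above map is spanned by $F_0$, and its cokernel by $x^9$. For $g=g_\Gamma+x^{10}+ux^9$, the image of $F_0$ is to first order a fixed non-zero multiple of $\bigl(u+\sum_{j\neq i}x_j\bigr)x^9$. Hence
\begin{equation}\label{e:linear}
\Phi_i=c\,\Bigl(u+\sum_{j\neq i}x_j\Bigr)+\text{higher order terms},\qquad c\neq0.
\end{equation}
These eleven linear forms are independent. So the $D_i$ have normal crossings in a small neighbourhood $V$ of the base point, and $\pi_1(V\cap U)=\ZZ^{11}$, with basis the meridians $\gamma_i$ of the $D_i$. A general point of $D_i\cap V$ consists of distinct points, ten of which lie on a smooth cubic. It therefore suffices to show that $\rho(\gamma_i)=1$ for all $i$. Set $\nu=\gamma_1\cdots\gamma_{11}$.

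\medskip\noindent
{\bf Claim 1.} {\it $\rho(\nu)=\rho(\gamma_k\gamma_l)$ for all $k<l$.}

\smallskip
Take $x_k=x_l=\eta\neq0$ small, and $x_j=0$ otherwise. The nine functions $\Phi_j$ with $j\neq k,l$ then agree. By~\eqref{e:linear} they vanish for some $u=-2\eta+O(\eta^2)$, and there $\Phi_k=\Phi_l\neq0$. Keep all points other than $p_l$ fixed, and let $p_l$ run through the exceptional curve of $p_k$. This sphere misses $D_k$ and $D_l$, since these conditions do not involve the direction $p_l$. There is a unique cubic through $p_k$ and the first eight points over $x=0$, and it is smooth, being close to $\Gamma$. For $j\neq k,l$ the sphere meets $D_j$ only where $p_l$ is the tangent direction of this cubic, and it does so transversally. A small loop around this point represents $\prod_{j\neq k,l}\gamma_j$, and it bounds the complementary disc in $U$.

\medskip\noindent
{\bf Claim 2.} {\it $\rho(\nu)^5=1$.}

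\smallskip
Restrict to $x_1=\dots=x_{11}=0$. Here all $\Phi_i$ agree with one function $\Phi$ of the $9$-jet of $g$, and $\nu$ is a meridian of $\{\Phi=0\}$ at the jet of $\Gamma$. For $g=x^3+vx^8$ the basis
$$
1,\;x,\;x^2,\;x^3,\;xy,\;x^2y,\;y^2,\;xy^2,\;y-x^3,\;y^3
$$
is mapped, modulo $x^{10}$, to $1,x,x^2,x^3,x^4+vx^9,x^5,x^6,x^7,vx^8,x^9$. So $\Phi=\pm v$. The hypersurface $\{\Phi=0\}$ is thus smooth at $g=x^3$. As $\Gamma$ was chosen close to $y=x^3$, the loop $\nu$ is freely homotopic in $U$ to a circle $|v|=\text{const}$. The circle action $(x,y)\mapsto(\zeta x,\zeta^3y)$ sends $v$ to $\zeta^{-5}v$. Hence $\nu^{-5}$ is freely homotopic to an orbit of a circle of projective transformations. Over such an orbit in $M_n$ the family is a product, and the claim follows.

\medskip
The elements $\rho(\gamma_i)$ commute. By Claim~1 they are all equal to one element $h$, and $h^9=1$. By Claim~2, $h^{55}=1$. Since $9$ and $55$ are coprime, $h=1$.
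\end{proof}

\subsection{End of the proof of Theorem~\ref{t:main}}
Assume first that $\alpha$ is strictly reduced and satisfies~\eqref{e:region}. The same then holds for $\alpha_t=(\mu;ta_1,\dots,ta_n)$, $0<t\leqslant1$. By Lemma~\ref{le:start} the group $\ct(\alpha_{t_0})$ is trivial for small $t_0$. No root is orthogonal to an $\alpha_t$, and the area of each torus class decreases with $t$. By local finiteness we can choose $t_0<t_1<\dots<t_N=1$ such that no torus class has area zero for $t_{j-1}<t<t_j$. Then $\mathcal W(\alpha_{t_j},\alpha_{t_{j-1}})$ consists of torus classes orthogonal to $\alpha_{t_j}$. Method~2 and Proposition~\ref{p:trivial} show inductively that all the groups $\ct(\alpha_{t_j})$ are trivial.

Now let $\alpha$ be reduced and satisfy~\eqref{e:region}. For small $\eps$ the class $\alpha'$ in~\eqref{e:perturb} is strictly reduced and satisfies~\eqref{e:region}, whence $\ct(\alpha')$ is trivial. By local finiteness, all classes in $\mathcal W(\alpha,\alpha')$ are orthogonal to $\alpha$. None of them is a torus class, since the finitely many torus classes orthogonal to $\alpha$ pair negatively with $\alpha'$. Method~2 and Lemma~\ref{le:sphere} therefore give $\ct(\alpha)=\cd(\alpha)$. This proves~(i), and with it Theorem~\ref{t:main}. \qed

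\begin{thebibliography}{99}

\bibitem{AKP} S.~Anjos, J.~K\c{e}dra and M.~Pinsonnault. Embedding more than 8 symplectic balls in $\CP^2$. arXiv:2605.24161.

\bibitem{BK} D.~Baraglia and H.~Konno. On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds. {\it J. Topol.} {\bf 15} (2022).

\bibitem{BP} O.~Buse and M.~Pinsonnault. Packing numbers of rational ruled four-manifolds. {\it J. Symplectic Geom.} {\bf 11} (2013).

\bibitem{CPP} P.~Chakravarthy, J.~Payette and M.~Pinsonnault. $J$-tamed inflation via tame to compatible deformations. Preprint, 2024.

\bibitem{CFS} D.~Cristofaro-Gardiner, D.~Frenkel and F.~Schlenk. Symplectic embeddings of four-dimensional ellipsoids into integral polydiscs. {\it Algebr. Geom. Topol.} {\bf 17} (2017).

\bibitem{DO} I.~Dolgachev and D.~Ortland. Point sets in projective spaces and theta functions. {\it Ast\'erisque} {\bf 165} (1988).

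\bibitem{EL} L.~Ein and R.~Lazarsfeld. Seshadri constants on smooth surfaces. {\it Ast\'erisque} {\bf 218} (1993).

\bibitem{Ev} J.~D.~Evans. Symplectic mapping class groups of some Stein and rational surfaces. {\it J. Symplectic Geom.} {\bf 9} (2011).

\bibitem{Gr} M.~Gromov. Pseudo holomorphic curves in symplectic manifolds. {\it Invent. Math.} {\bf 82} (1985).

\bibitem{HLS} H.~Hofer, V.~Lizan and J.-C.~Sikorav. On genericity for holomorphic curves in four-dimensional almost-complex manifolds. {\it J. Geom. Anal.} {\bf 7} (1997).

\bibitem{KK} Y.~Karshon and L.~Kessler. Distinguishing symplectic blowups of the complex projective plane. {\it J. Symplectic Geom.} {\bf 15} (2017).

\bibitem{Kr} P.~Kronheimer. Some non-trivial families of symplectic structures. Preprint, Harvard University.

\bibitem{LLW} J.~Li, T.-J.~Li and W.~Wu. Symplectic Torelli groups of rational surfaces. arXiv:2212.01873.

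\bibitem{LL1} T.-J.~Li and A.-K.~Liu. Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$. {\it J. Differential Geom.} {\bf 58} (2001).

\bibitem{LL2} T.-J.~Li and A.-K.~Liu. Family Seiberg--Witten invariants and wall crossing formulas. {\it Comm. Anal. Geom.} {\bf 9} (2001).

\bibitem{LW} T.-J.~Li and W.~Wu. Lagrangian spheres, symplectic surfaces and the symplectic mapping class group. {\it Geom. Topol.} {\bf 16} (2012).

\bibitem{M1} D.~McDuff. From symplectic deformation to isotopy. In: {\it Topics in symplectic 4-manifolds}, International Press, 1998.

\bibitem{M2} D.~McDuff. Symplectomorphism groups and almost complex structures. In: {\it Essays on geometry and related topics}, Monogr. Enseign. Math. {\bf 38}, 2001.

\bibitem{MO} D.~McDuff and E.~Opshtein. Nongeneric $J$-holomorphic curves and singular inflation. {\it Algebr. Geom. Topol.} {\bf 15} (2015).

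\bibitem{OO} H.~Ohta and K.~Ono. Symplectic fillings of the link of simple elliptic singularities. {\it J. Reine Angew. Math.} {\bf 565} (2003).

\bibitem{Pi} M.~Pinsonnault. Maximal compact tori in the Hamiltonian group of 4-dimensional symplectic manifolds. {\it J. Mod. Dyn.} {\bf 2} (2008).

\bibitem{Se} P.~Seidel. Lectures on four-dimensional Dehn twists. In: {\it Symplectic 4-manifolds and algebraic surfaces}, Lecture Notes in Math. {\bf 1938}, Springer, 2008.

\bibitem{SS} V.~Shevchishin and G.~Smirnov. Elliptic diffeomorphisms of symplectic 4-manifolds. {\it J. Symplectic Geom.} {\bf 18} (2020).

\bibitem{Si} J.-C.~Sikorav. The gluing construction for normally generic $J$-holomorphic curves. In: {\it Symplectic and contact topology: interactions and perspectives}, Fields Inst. Commun. {\bf 35}, 2003.

\bibitem{Sm} G.~Smirnov. Symplectic mapping class groups of blowups of tori. {\it J. Topol.} {\bf 16} (2023).

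\bibitem{Ta} C.~H.~Taubes. More constraints on symplectic forms from Seiberg--Witten invariants. {\it Math. Res. Lett.} {\bf 2} (1995).

\end{thebibliography}

\end{document}
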